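\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\rH}{\mathrm H}
\newcommand{\rN}{\mathrm N}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
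\newcommand{\ord}{\operatorname{ord}}

\title{Counting dihedral quintic extensions \\ and $5$-isogeny Selmer groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every Galois module of order five over every number field, we determine the average size of the Selmer groups of its quadratic twists.
We deduce Malle's conjecture for dihedral quintic extensions of any number field, and the average size of the Selmer group of any $5$-isogeny in a family of quadratic twists.
\end{abstract}

\section{Introduction}

Brumer's polynomial
\[
\mathrm{Bru}(a,b;X):=X^5+(a-3)X^4-(a-b-3)X^3+(a^2-a-2b-1)X^2+bX+a
\]
is generic for the dihedral group $\mathcal D_5$ of order $10$.
Kida, Rikuna, and Sato attach to $(a,b)$ a quadratic twist $\phi^\ast:E^\ast_{a,b}\to E_{a,b}$ of a $5$-isogeny depending only on $a$, and to each point $P$ of $E_{a,b}$ a specialization $\mathrm{Bru}(P;X)$.
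They prove the following classification.

\begin{theorem}[Kida, Rikuna, and Sato \cite{KRS}]\label{thm:KRS}
The splitting fields of the irreducible polynomials $\mathrm{Bru}(P;X)$ with $P\in E_{a,b}(\Q)$ correspond bijectively to the subgroups of order $5$ of $E_{a,b}(\Q)/\phi^\ast E^\ast_{a,b}(\Q)$.
\end{theorem}

Both sides are described by classes in $\rH^1(\Q,M_D)$, where $M_D$ is a quadratic twist of a Galois module $M$ of order five.
One would like to know how many such classes there are as $D$ varies.
For modules of order three this is well understood, because the classes are represented by binary cubic forms.
Davenport and Heilbronn \cite{DH} counted cubic fields, Datskovsky and Wright \cite{DW} did so over every number field, and the analogue for isogenies is the following.

\begin{theorem}[Bhargava, Klagsbrun, Lemke Oliver, and Shnidman \cite{BKLS}]
Let $\phi$ be a $3$-isogeny of abelian varieties over a number field.
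In a family of quadratic twists $\phi_D$ defined by finitely many local conditions, the average size of the Selmer group of $\phi_D$ is one plus the average of $\prod_v|\mathrm{coker}\,\phi_D(k_v)|/|\ker\phi_D(k_v)|$.
\end{theorem}

For modules of order five the literature contains only estimates; see \cite{Ell} for a recent survey.
Malle \cite{Mal} predicts that a number field has about $cX^{1/2}$ quintic $\mathcal D_5$-extensions with discriminant of norm at most $X$.
Over $\Q$, Kl\"uners \cite{Klu} proved a lower bound of this order and the upper bound $X^{3/4+\eps}$.
The exponent was lowered in \cite{CT,FW,KT}, but not to $1/2$.
The related bound of Heath-Brown and Pierce \cite{HP} for the total $5$-torsion in class groups of imaginary quadratic fields is $X^{5/4+\eps}$, where $X$ is expected.

In this paper we settle the counting problem for all modules of order five over all number fields.
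This includes the modules which are not quadratic twists of $\Z/5\Z$ or $\mu_5$, and which arise from general points of $X_0(5)$.

We represent the classes by pairs of Bhargava's cubes \cite{Bha}.
These pairs form a twisted linear section of codimension four of the cone over the spinor tenfold.
Over $\mathbb C$ this section was found by Liu and Manivel \cite{LM}.
The pure spinors index the Fourier coefficients of the theta function of $E_6$, so the number of points on the section is an integral of this function over a torus.
Square-root cancellation would give an error as large as the main term.
Ratner's theory supplies the further saving, because the torus equidistributes and the theta function has mean zero.

Ratner's theory was used in this way for quadratic forms by Eskin, Margulis, and Mozes \cite{EMM1,EMM2} and, with theta sums, by Marklof \cite{Mar}.
Our moment estimates follow the method of \cite{EMM1}, with a modified height suggested by \cite{EMM2,Kim}.
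The passage from points to orbits follows the pattern of \cite{DW,BKLS}, and one estimate in the cusp adapts an argument of \cite{Sou,HP}.

\section{Selmer groups of quadratic twists}

We begin with notation.
Let $k$ be a number field of degree $n$ with adele ring $\A$.
Let $q_v$ be the size of the residue field at $v$, and put $q_v^{-1}:=0$ if $v\mid\infty$.
Let $M$ be a Galois module of order $5$.
For $D\in k^\times$, let $M_D$ be its twist by $k(\sqrt D)/k$, and let $\fd_D$ be the discriminant of this extension.

Fix a finite set $\Sigma$ of places containing those dividing $10\infty$ and those where $M$ ramifies.
For each $v\in\Sigma$ fix a class $D_v\in k_v^\times/k_v^{\times2}$ and a subset $\cL_v=-\cL_v$ of $\rH^1(k_v,M_{D_v})$.
Put
\[
\mathcal F(X):=\{D\in k^\times/k^{\times2}\mid D=D_v\text{ for all }v\in\Sigma,\ \rN\fd_D\le X\}.
\]
For such $D$, let $\Sel(D)$ be the set of classes in $\rH^1(k,M_D)$ which lie in $\cL_v$ for $v\in\Sigma$ and are unramified outside $\Sigma$.
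Our main theorem is as follows.

\begin{theorem}\label{thm:main}
For every $k$, every $M$, and every choice of local data,
\[
\lim_{X\to\infty}\frac1{|\mathcal F(X)|}\sum_{D\in\mathcal F(X)}|\Sel(D)\setminus\{0\}|
=\prod_{v\in\Sigma}\frac{|\cL_v|}{|M_{D_v}(k_v)|}.
\]
\end{theorem}

For $v\notin\Sigma$, the unramified subgroup of $\rH^1(k_v,M_D)$ has order $|M_D(k_v)|$ and index at most $5$.
The whole group vanishes if $\ord_vD$ is odd.
In particular we may enlarge $\Sigma$ freely in the proof, which occupies Sections~\ref{sec:cubes}--\ref{sec:proof}.
The following consequences are derived at the end of Section~\ref{sec:proof}.

\begin{corollary}\label{cor:malle}
The number of isomorphism classes of quintic $\mathcal D_5$-extensions of $k$ with discriminant of norm at most $X$ is asymptotic to
\[
\frac14\,\operatorname*{Res}_{s=1}\zeta_k(s)\prod_v\Bigl(\frac{1-q_v^{-1}}{10}\sum_{\varrho}\rN(\mathrm{disc}\,\varrho)^{-1/2}\Bigr)\cdot X^{1/2}.
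\]
Here $\varrho$ runs over the continuous homomorphisms $\mathrm{Gal}(\overline{k_v}/k_v)\to\mathcal D_5$, and $\mathrm{disc}\,\varrho$ is the discriminant of the associated quintic algebra, taken to be $1$ if $v\mid\infty$.
\end{corollary}

\begin{corollary}\label{cor:isogeny}
Let $\phi$ be a $5$-isogeny of abelian varieties over $k$, and let $\Sigma$ contain the places of bad reduction.
The average size of the Selmer group of $\phi_D$ over $\mathcal F(X)$ tends to $1+c$, where
\[
c:=\prod_{v\in\Sigma}\frac{|\mathrm{coker}\,\phi_{D_v}(k_v)|}{|\ker\phi_{D_v}(k_v)|}.
\]
If $\phi$ is an isogeny of elliptic curves and $c=1$, then the twists with trivial $5$-Selmer group have lower density at least $3/4$.
\end{corollary}

\begin{corollary}\label{cor:class}
Let $K$ run over the quadratic extensions of $k$ with prescribed behaviour at finitely many places, including all the infinite ones.
If $r$ infinite places of $k$ split in $K$, the $5$-torsion of the relative class group of $K/k$ has average size $1+5^{-r}$, as predicted by Cohen and Martinet \cite{CM}.
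\end{corollary}

We use self-dual local measures for a fixed character $e$ of $\A/k$, and Tamagawa measures on adelic points.
Real numbers act on adeles at the infinite places.
Implied constants may depend on $k$, $M$, $\Sigma$, $\eps$ and the test functions.

\section{Cubes associated with a module of order five}\label{sec:cubes}

Let $A$ and $B$ be planes with bases $a_0,a_1$ and $b_0,b_1$ and coordinates $x_0,x_1$ and $y_0,y_1$.
Consider the $16$-dimensional space of pairs $Q=(S,T)$ of trilinear forms on $A\times A\times B$ and on $A\times B\times B$.
Fixing one argument leaves a $2\times2$ matrix.
Let $\cS$ be the cone on which, for all $a\in A$ and $b\in B$,
\begin{equation}\label{eq:cone}
\begin{gathered}
\det S(\cdot,a,\cdot)=\det T(a,\cdot,\cdot),\qquad \det S(\cdot,\cdot,b)=-\det T(\cdot,b,\cdot),\\
\det\bigl(S(a,\cdot,\cdot)+T(\cdot,\cdot,b)\bigr)=\det S(a,\cdot,\cdot)+\det T(\cdot,\cdot,b).
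\end{gathered}
\end{equation}
Write the matrices $S(a_0,\cdot,\cdot)$, $S(a_1,\cdot,\cdot)$, $T(\cdot,\cdot,b_0)$, $T(\cdot,\cdot,b_1)$ as
\[
\begin{pmatrix}p_0&p_{25}\\-p_{15}&p_{12}\end{pmatrix},\quad
\begin{pmatrix}p_{34}&p_1\\p_2&p_5\end{pmatrix},\quad
\begin{pmatrix}p_{45}&p_{24}\\p_{14}&-p_3\end{pmatrix},\quad
\begin{pmatrix}p_{35}&p_{23}\\p_{13}&p_4\end{pmatrix}.
\]
Expand \eqref{eq:cone}, and take the sum and difference of the middle coefficients in its first line.
The ten equations become
\[
p_0p_i=(-1)^{i+1}\mathrm{Pf}_i,\qquad \textstyle\sum_jp_{ij}p_j=0\qquad(1\le i\le5),
\]
where $\mathrm{Pf}_i$ is the Pfaffian of the alternating matrix $(p_{jl})$ with the index $i$ deleted.
Thus $\cS$ is the cone of pure spinors.
It has dimension $11$, and its linear automorphism group is $G^\sharp:=\Gm\cdot\Spin_{10}$.

Let $L$ be the span of the linear forms
\[
\ell_1:=p_{24}-p_{35},\quad \ell_{-1}:=p_{13}+p_3,\quad \ell_2:=p_{15}+p_{34},\quad \ell_{-2}:=p_{12}-p_1,
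\]
and put $\cV:=\cS\cap L^\perp$.
The forms vanish exactly when $S$ is symmetric in $A$ and $T$ is symmetric in $B$, and we then regard $S,T$ as cubic polynomials.
On $\sum\lambda_j\ell_j$, four of the equations of the dual cone reduce to $\lambda_j^2=0$.
Hence $L$ contains no nonzero pure spinor, and the intersection is transversal away from $0$ (see \cite[Lemma 2.2]{LM}).
In particular $\cV$ is irreducible of dimension $7$.

The group $H:=\SL(A)\times\SL(B)$ acts on $\cS$ and preserves $L$.
So does the group $H^+$ of pairs in $\mathrm{GL}(A)\times\mathrm{GL}(B)$ with equal determinants, acting by substitution followed by division by the determinant.
Let $D(Q)$ be the discriminant of the quadratic form $\det S(\cdot,a,\cdot)$.
It is also the discriminant of $\det S(\cdot,\cdot,b)$, and $H^+$ multiplies it by the square of the determinant.
Let $\cV_D$ denote its fibres.
As coordinates on $\cV$ we use
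\[
s_{i+j}=S(a_i,a_j,b_0),\quad s'_{i+j}=S(a_i,a_j,b_1),\quad t_{i+j}=T(a_0,b_i,b_j),\quad t'_{i+j}=T(a_1,b_i,b_j).
\]
Their weights under the diagonal torus of $H$ are $(2-2i,\pm1)$ for $s_i,s'_i$ and $(\pm1,2-2i)$ for $t_i,t'_i$.

\begin{lemma}\label{lem:normal}
Let $Q\in\cV(K)$ and $D(Q)=r^2$ with $r\in K^\times$, where $K$ has characteristic $0$.
Then $Q$ is $H(K)$-equivalent to a pair
\[
S=c_1x_0^2y_0+c_2x_1^2y_1,\qquad T=c_3x_1y_0^2+c_4x_0y_1^2,\qquad c_1c_2=c_3c_4=r.
\]
For $D\ne0$, the fibre $\cV_D$ is geometrically a single $H$-orbit with stabilizer $\mu_5$.
\end{lemma}

\begin{proof}
We may assume $\det S(\cdot,a,\cdot)=rx_0x_1$ and $\det S(\cdot,\cdot,b)=ry_0y_1$.
The first identity says that $(s_1,s_1')$ is parallel to each of the independent vectors $(s_0,s_0')$ and $(s_2,s_2')$, so it is zero.
Comparing middle coefficients gives $s_2s_0'=0$ and $s_0s_2'=r$.
Then $s_0s_2=s_0's_2'=0$ gives $s_2=s_0'=0$.
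The form $T$ is treated in the same way.
The stabilizer of the two quadratic forms is the diagonal torus.
It acts on $(c_1,c_4)$ through the isogeny $(\lambda,\mu)\mapsto(\lambda^2\mu,\lambda\mu^{-2})$, whose kernel is $\mu_5$.
\end{proof}

Let $Q_1$ be the pair with all $c_i=1$.
Let $\sigma$ be the map $a_0\mapsto b_0\mapsto a_1\mapsto b_1\mapsto a_0$.
It acts on pairs by
\[
(\sigma S)(a',a,b)=T(\sigma b,\sigma a,\sigma a'),\qquad (\sigma T)(a,b,b')=S(\sigma b',\sigma b,\sigma a).
\]
This action preserves \eqref{eq:cone}, $L$, $D$ and $Q_1$.
So $\sigma$ is an element of order $4$ of $G^\sharp$.
It normalizes $H$, induces a generator of $\mathrm{Aut}(\mu_5)$ on the stabilizer of $Q_1$, and its square lies in the image of $H^+$.

Let $g_r\in H^+$ multiply $x_0+x_1$ and $y_0+y_1$ by $r$ and fix $x_0-x_1$ and $y_0-y_1$.
It commutes with $\sigma$, and
\[
Q_D:=g_{\sqrt D}\,Q_1=Q_1+\tfrac14(D-1)(x_0+x_1)(y_0+y_1)(x_0+x_1+y_0+y_1)
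\]
is a point of $\cV_D$ fixed by $\sigma$.
Since $g_{-1}$ inverts $\mu_5$, its stabilizer is the twist of $\mu_5$ by $\sqrt D$.

Now choose a homomorphism $\chi$ from $\mathrm{Gal}(\overline k/k)$ to $\langle\sigma\rangle$ which twists $\mu_5$ into $M$.
Replacing $M$ by a quadratic twist only permutes the families in Theorem~\ref{thm:main}.
So we assume that $\chi$ is trivial or surjective.
The stabilizer of $Q_1$ in $G^\sharp$ is an extension of $\Gm$ by $\SL_5\ltimes\mathbb G_a^{10}$, so $\chi$ is a coboundary in this group.
Consequently the twists of $L$, $\cV$, $H$ and $D$ by $\chi$ live on the \emph{untwisted} cone $\cS$.
We denote the twists by the same letters, and call the original objects \emph{standard}.

Let $F$ be the quadratic algebra defined by $\chi^2$.
The twist of $A\oplus B$ is a plane over $F$, so $H=\mathrm{Res}_{F/k}\SL_2$.
Over a field which splits $F$, the cocycle has values in $H^+$, whose first cohomology is trivial.
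Over such a field the data therefore become standard, with $D$ multiplied by a constant.
This applies to $F$ itself if it is a field, and to every $k_v$ with $v\mid\infty$.

The point $Q_D$ is rational and has stabilizer $M_D$.
As $\rH^1(K,H)$ is trivial, we obtain
\begin{equation}\label{eq:orbits}
H(K)\backslash\cV_D(K)=\rH^1(K,M_D)\qquad(K\supset k,\ D\in K^\times).
\end{equation}
The class of $Q$ is zero if and only if $Q$ becomes $H^+$-equivalent to $Q_1$ over a tower of quadratic extensions.

In the standard model the class can be read off as follows.
Put
\[
\mathsf a:=\det S(\cdot,a_0,\cdot),\qquad \mathsf z:=T(a_0,b,b)\quad\text{with }b:=s_0'b_0-s_0b_1.
\]
These have degrees $2$ and $3$, and weights $(2,0)$ and $(5,0)$.
In the coordinates of Lemma~\ref{lem:normal}, evaluate $\delta:=rc_1^2c_4x_0^5$ and $\delta':=-rc_2^2c_3x_1^5$ at the vector $a_0$.
Then $\delta\delta'=-\mathsf a^5$ and $\delta-\delta'=r\mathsf z$.
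The sum $\mathsf w:=\delta+\delta'$ is rational, and
\begin{equation}\label{eq:w}
\mathsf w^2=D\mathsf z^2-4\mathsf a^5.
\end{equation}
If $D$ is not a square, then $\mathsf a\ne0$, and by Lemma~\ref{lem:normal} the class of $\delta/\delta'$ modulo fifth powers detects the class of $Q$.
So $(\mathsf a,\mathsf z,\mathsf w)$ determines $D$ and the orbit up to sign when $\mathsf z\neq0$, and the class is zero when $\mathsf z=0$.

We next count integral points in a rational orbit.

\begin{lemma}\label{lem:integral}
For almost all $v$ the following holds, with absolute implied constants.
Let $Q\in\cV(k_v)$ and $\ord_vD(Q)\in\{2\epsilon,2\epsilon+1\}$ with $\epsilon\ge0$.
Let $m(Q)$ be the number of cosets $H(\cO_v)h$ such that $hQ$ is integral.
\begin{enumerate}
\item If $\epsilon=0$, then $m(Q)$ is $1$ or $0$ according as the class of $Q$ is unramified or not.
\item If $\epsilon=1$, then $m(Q)\ll1$. In general $m(Q)\ll q_v^{\epsilon}$.
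\end{enumerate}
\end{lemma}

\begin{proof}
Let $k'$ be $k_v$ or $F\otimes k_v$ according as $v$ is split or inert in $F$.
Let $q'$ be the size of its residue field and $\varpi$ a uniformizer.
By Lang's theorem the integral model is standard over $k'$.
Put $K:=k'[\sqrt D]$ and $\pi(\xi):=(\xi-\bar\xi)/\sqrt D$.
By Lemma~\ref{lem:normal} and descent, we may identify $A$ and $B$ with $K$ so that
\[
S=\pi(\delta_1\alpha\alpha'\beta),\qquad T=\pi(\delta_2\bar\alpha\beta\beta')\qquad(\delta_1,\delta_2\in K^\times).
\]

A coset counted by $m(Q)$ is a pair of lattices $A_0,B_0$ of prescribed covolumes on which $S$ and $T$ are integral.
Let the two quadratic forms have contents $\varpi^i$ and $\varpi^j$ on them.
By symmetry assume $j\le i\le\epsilon$.
Then $A_0=\alpha\cO'$ and $B_0=\beta\cO''$, where $\cO'\supset\cO''$ are the orders of discriminants $D/\varpi^{2i}$ and $D/\varpi^{2j}$.
The pairing $\varpi^i\pi$ is perfect on $\cO'$.
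Therefore
\[
\varpi^{-i}\delta_1\alpha^2\beta\,\cO'\qquad\text{and}\qquad\varpi^{-i}\delta_2\bar\alpha\beta^2\,\cO'
\]
are integral ideals.
The determinants in \eqref{eq:cone} show that their indices are $q'^{\,j}$ and $q'^{\,2j-i}$.

A monic quadratic polynomial has at most $2q'^{\lfloor l/2\rfloor}$ roots modulo $\varpi^l$.
Hence $\cO'$ has $O(q'^{\lfloor l/2\rfloor})$ principal ideals of index $q'^{\,l}$.
The two ideals determine $\alpha\cO'$ and $\beta\cO'$ up to the $15$-torsion of $K^\times/\cO'^\times$.
This torsion is bounded, and it is trivial if $\cO'$ is maximal.
Finally, $\beta\cO'$ leaves $O(q'^{\,i-j})$ choices for $B_0$.
In the split case we get
\[
m(Q)\ll\sum_{j\le i\le\min(\epsilon,2j)}q_v^{\lfloor j/2\rfloor+\lfloor j-i/2\rfloor+i-j},
\]
and each exponent is at most $(i+j)/2$.
In the inert case $B_0$ is the conjugate of $A_0$.
Then $i=j$, the first ideal determines the second, and $m(Q)\ll\sum_{i\le\epsilon}q_v^{2\lfloor i/2\rfloor}$.
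This proves (2), and shows that $m(Q)\le1$ if $\epsilon=0$.

If $D$ is a unit, $\cV_D$ is the quotient of $H$ by the \'etale group $M_D$ over $\cO_v$.
Lang's theorem then shows that the integral points represent exactly the unramified classes.
If $\ord_vD=1$, there is only one class, and it contains the integral point $Q_D$.
\end{proof}

The cone $\cS\setminus0$ carries a $\Spin_{10}$-invariant gauge form, homogeneous of degree $8$.
Dividing by $d\ell_1\,d\ell_{-1}\,d\ell_2\,d\ell_{-2}$, or by its twisted analogue, gives an $H$-invariant gauge form on $\cV\setminus0$ of degree $4$.
Its pullback under $(D,h)\mapsto hQ_D$ is $c\,dD\,dh$, where $c$ is an $H$-invariant function of degree $0$, hence a constant in $k^\times$.
For a point $Q\in\cV_D(k_v)$ of class $\xi$, put $O(\Phi;D,\xi):=\int_{H(k_v)}\Phi(hQ)\,dh$.
Then
\begin{equation}\label{eq:mass}
\int_{\cV(k_v)}\Phi=|c|_v\int_{k_v}\sum_{\xi\in\rH^1(k_v,M_D)}\frac{O(\Phi;D,\xi)}{|M_D(k_v)|}\,dD.
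\end{equation}

\section{The theta function}

Let $G$ be the split simply connected group of type $E_6$.
Its simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in Bourbaki, and $\rho=\sum\omega_i$.
We identify weights with coweights, put $Z:=\omega_1$, and write a weight as
\[
\mu=\tfrac34zZ+\mu',\qquad z=\langle\mu,Z\rangle,\qquad \mu'=\textstyle\sum_{i=1}^5\mu_ie_i,
\]
with the usual coordinates for $D_5$.
The roots with $z=1$ span an abelian algebra $\fu$, with exponential map $u:\fu\to G$.
The centralizer of $Z$ acts on $\fu^\ast$ through $G^\sharp$, and we identify $\fu^\ast$ with the space of pairs $Q$.
Thus $L\subset\fu$, and the coordinates $p_0,p_{ij},p_i$ are root vectors with $\mu'=\frac12\sum\pm e_l$.
There are no minus signs for $p_0$, minus signs at $i$ and $j$ for $p_{ij}$, and minus signs away from $i$ for $p_i$.

Let $V_i$ be the fundamental representation with highest weight vector $\bv_i$, and let $\|\cdot\|=\prod_v|\cdot|_v$ be the standard adelic norm on it.
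On $\mathcal X:=G(\A)/G(k)$ put
\[
h_i(g):=\max_{\gamma\in G(k)}\|g\gamma\bv_i\|^{-1}.
\]
By reduction theory, each point of $\mathcal X$ is a bounded translate of $a^{-1}$, where $a$ is in the real split torus and $a^{\alpha_i}\gg1$ for all $i$.
Here $a^\lambda$ is the idele norm of $\lambda(a)$.
The product formula gives $h_i\asymp a^{\omega_i}\gg1$.
It also gives $\|a^{-1}\bv\|\gg a^{\alpha_i-\omega_i}$ for rational $\bv\notin k\bv_i$.
Now $2\omega_i-\alpha_i=\sum_{j\sim i}\omega_j$, summed over the neighbours of $i$.
Therefore
\begin{equation}\label{eq:unique}
\|g\bv\|^{-2}\ll\prod_{j\sim i}h_j(g)\qquad\text{for all }\bv\in V_i(k)\text{ outside one line.}
\end{equation}

For finite $v$ put $W_v(Q):=\sum_{j=0}^{\ord_vQ}q_v^{2j}$ on $\fu^\ast(k_v)\setminus0$.
This is zero unless $Q$ is integral.
We call $\Phi=\Phi_\Sigma\otimes\bigotimes_{v\notin\Sigma}W_v$ \emph{admissible} if $\Phi_\Sigma$ is smooth and compactly supported in $\prod_{v\in\Sigma}(\fu^\ast(k_v)\setminus0)$.
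Here $\Sigma$ may be any finite set containing the infinite and the ramified places of $k$.

\begin{proposition}\label{prop:theta}
Let $\Phi$ be admissible.
There is a smooth integrable function $\theta_\Phi$ on $\mathcal X$ with mean zero such that
\begin{equation}\label{eq:thetabound}
|\theta_\Phi|\ll h_1^3+h_6^3+h_2^2+h_4\log\bigl(2+\textstyle\sum h_i\bigr)
\end{equation}
and, for $b\in G(k_\infty)$ centralizing $Z$ and $x\in\fu(\A)$,
\begin{equation}\label{eq:fourier}
\theta_\Phi(b\,u(x))=\|b\bv_1\|^{-3}\sum_{Q\in\cS(k)\setminus0}\Phi(bQ)\,e(\langle Q,x\rangle).
\end{equation}
\end{proposition}

\begin{proof}
Consider the Eisenstein series $\sum\|g\bv\|^{-s}$, summed over the lines in $G(k)\bv_1$.
Its constant term along the Borel subgroup is a sum over the order ideals in the set of roots of $\fu$.
A root of height $l$ in the ideal contributes the factor $\xi(s-l)/\xi(s-l+1)$, where $\xi$ is the completed zeta function of $k$.
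At $s=3$ this factor has a pole for $l=2$, equals $-1$ for $l=3$, vanishes for $l=4$, and is finite and nonzero otherwise.

There is one root of each of the heights $1,2,3$, and there are two of height $4$.
So only the seven ideals not containing both of the latter survive.
The poles of the two ideals with two and three elements cancel.
Hence the series is regular at $s=3$.
The constant term of its value $\theta$ is a linear combination of
\begin{equation}\label{eq:constant}
a^{3\omega_1},\quad a^{3\omega_1-2\alpha_1},\quad a^{\omega_4},\quad a^{\omega_4}\log a^{\alpha_4},\quad a^{2\omega_2},\quad a^{3\omega_6-2\alpha_6},\quad a^{3\omega_6}.
\end{equation}
On a Siegel set an automorphic form is bounded by its cuspidal exponents \cite[Lemma I.4.1]{MW}.
This gives \eqref{eq:thetabound} for $\theta$, and shows that $\theta$ is square-integrable.

It follows that $\theta$ generates the irreducible spherical representation with parameter $\rho-\omega_4$.
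In particular it is orthogonal to the constants.
This representation is the minimal one \cite{KS,GRS}; see also \cite{GMV}.
By \cite[Theorem A]{GGKPS}, the Fourier coefficient of $\theta$ along $\fu$ at $Q\ne0$ vanishes unless $Q$ is pure.
For pure $Q$ it is a rational translate of the Whittaker coefficient supported on $\alpha_1$.

To compute the latter, take the constant term down to the $\SL_2$ of $\alpha_1$.
It is orthogonal to cusp forms, so it is determined by \eqref{eq:constant}.
The last five terms there are invariant under this $\SL_2$, and the first two give its Eisenstein series of parameter $3/2$.
By the classical Fourier expansion of that series, the coefficient of $\theta$ at $Q$ is a nonzero constant times
\[
\|b\bv_1\|^{-3}\prod_vW_v(bQ)
\]
for every adelic $b$ centralizing $Z$.
Here $W_v$ is rescaled by the different at the ramified places.
At the infinite places it is a positive function of $|Q|_v$, given by a $K$-Bessel function.

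Choose a central element $b_0$ of the Levi subgroup over $k_\Sigma$ such that $\prod_{v\in\Sigma}W_v(b_0Q)$ is positive on the support of $\Phi_\Sigma$.
The quotient of $\Phi_\Sigma$ by this function is the Fourier transform of a Schwartz--Bruhat function $\psi$ on $\fu(k_\Sigma)$ with $\int\psi=0$.
A constant multiple of $\int\psi(y)\,\theta(b_0u(y)g)\,dy$ then has all the required properties.
\end{proof}

\section{Expanding tori}

Let $0\le\tau_1,\tau_2\le3/20$, with $\tau_1=\tau_2$ if $F$ is a field, and put $R:=e^t$ for $t\geq 0$.
At each infinite place we use coordinates in which $L$, and the diagonal torus of $H$, are standard.
Put
\[
b:=Z+b',\qquad b':=2\tau_1e_1+2\tau_2e_2+(\tau_1+\tau_2)e_3+(\tau_1-\tau_2)e_4,
\]
and $b_t:=\exp(tb)\in G(k_\infty)$.
Then $b_t$ multiplies $\ell_{\pm j}$ by $R^{1\pm\tau_j}$.
On points of $\cV$ it divides a coordinate of weight $(i,j)$ by $R^{1+i\tau_1+j\tau_2}$.
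Also $\|b_t\bv_1\|^{-3}=R^{-4n}$.
Let $\nu_t$ be the image in $\mathcal X$ of the probability measure on $L(\A)/L(k)$ under $x\mapsto b_tu(x)$.
In this section we estimate $\theta_\Phi$ with respect to $\nu_t$.

Let $\mu$ be a Weyl conjugate of $\omega_i$.
Call $j\in\{\pm1,\pm2\}$ \emph{active} if one of the two roots occurring in $\ell_j$ has negative product with $\mu$.
With $\zeta:=3z/2$, we find that
\begin{equation}\label{eq:inactive}
\begin{aligned}
\pm1\text{ is inactive}&\iff\zeta\pm\mu_1\ge|\mu_2-\mu_3+\mu_4\mp\mu_5|,\\
\pm2\text{ is inactive}&\iff\zeta\pm\mu_2\ge|\mu_1-\mu_3-\mu_4\pm\mu_5|.
\end{aligned}
\end{equation}
Let $r(\mu)$ be the sum of the numbers $1\pm\tau_j$ over the active indices $\pm j$.
Put
\[
\kappa(\mu,c):=-c\langle\mu,b\rangle-r(\mu),\qquad(c_1,\dots,c_6):=(3,2,\tfrac32,1,\tfrac32,3).
\]

\begin{lemma}\label{lem:table}
For the conjugate $\mu=-\omega_1$ of $\omega_6$ we have $\kappa(\mu,c)=4c/3-4$.
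For every other conjugate $\mu$ of any $\omega_i$,
\[
\kappa(\mu,c_i)\le-1+7\max(\tau_1,\tau_2)+3\min(\tau_1,\tau_2)\le2\tau_1+2\tau_2-\tfrac1{10}.
\]
\end{lemma}

\begin{proof}
The first assertion is immediate.
For the second, assume $\tau_1\ge\tau_2$; the other case is symmetric.
Up to permutations and signs, the pairs $(|z|;\mu')$ are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|l}
i&c_i&(|z|;\mu')\\\hline
1,6&3&(\frac43;0),\ (\frac23;1,0,0,0,0),\ (\frac13;\frac12,\frac12,\frac12,\frac12,\frac12)\\
2&2&(1;\frac12,\frac12,\frac12,\frac12,\frac12),\ (0;1,1,0,0,0)\\
3,5&\frac32&(\frac53;\frac12,\frac12,\frac12,\frac12,\frac12),\ (\frac43;1,1,0,0,0),\ (\frac23;1,1,1,0,0),\ (\frac13;\frac32,\frac12,\frac12,\frac12,\frac12)\\
4&1&(2;1,1,1,0,0),\ (1;\frac32,\frac32,\frac12,\frac12,\frac12),\ (0;2,1,1,0,0)
\end{array}
\]
The two largest entries of $b'$ are $2\tau_1$ and $\tau_1+\tau_2$, and the entries sum to $4\tau_1+2\tau_2$.
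So in each case, and for every choice of signs,
\begin{equation}\label{eq:skew}
c_i|\langle\mu',b'\rangle|\le6\tau_1+3\tau_2.
\end{equation}

We claim that the number $N$ of active indices is at least $1-c_iz$.
If $z<0$, then by \eqref{eq:inactive} an inactive index $\pm j$ has $\pm\mu_j\ge|\zeta|$, so $N\ge2$.
The table then gives $N=4$ whenever $c_iz\le-2$, except for $(\frac23;1,0,0,0,0)$, where $N\ge3$.
If $N=0$, then \eqref{eq:inactive} gives $|\mu_1|,|\mu_2|,|\mu_5|\le\zeta$ and $|\mu_3|,|\mu_4|\le2\zeta$.
This is impossible when $c_iz$ is $0$ or $\frac12$.
These cases prove the claim.

We have $r(\mu)\ge N-\tau_1$ unless the active set is $\{-1,-2\}$, and the lemma then follows from \eqref{eq:skew}.
In the remaining case $r(\mu)=2-\tau_1-\tau_2$.
If $z\ge0$, there is a whole unit to spare.
If $z<0$, then $c_i\mu_2\ge3/4$.
Applying \eqref{eq:skew} with the sign of $\mu_2$ reversed gives $-c_i\langle\mu',b'\rangle\le6\tau_1$, which suffices.
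\end{proof}

\begin{lemma}\label{lem:local}
Let $v\mid\infty$, and let $\mathcal B_v$ be the unit ball of $L(k_v)$.
Let $c>0$, and let $\kappa$ be the maximum of $\kappa(\mu,c)$ over the conjugates $\mu$ of $\omega_i$.
Uniformly in $\tau_1,\tau_2$, $t\ge0$ and $\bv\in k_v^\times G(k_v)\bv_i$,
\[
\int_{\mathcal B_v}|b_tu(x)\bv|_v^{-c}\,dx\ll e^{[k_v:\mathbb R](\kappa+\eps)t}\,|\bv|_v^{-c}.
\]
\end{lemma}

\begin{proof}
We treat a real place; at a complex place all exponents double.
Moving $(\tau_1,\tau_2)$ to a point of a fine finite net costs a factor $e^{\eps t}$.
So we may assume that no root vanishes on $b$.

The flag variety $Y\subset\mathbb P(V_i)$ has a standard affine chart around the line of weight $\mu$.
Its coordinates $z_\alpha$ are indexed by the roots with $\langle\mu,\alpha\rangle<0$, and $b_s$ multiplies $z_\alpha$ by $e^{s\langle\alpha,b\rangle}$.
Let $Y_\mu(C)$ be the box $\max|z_\alpha|<C$.
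For some $C$ these boxes cover $Y$.
Fix a small $\delta>0$, so that the boxes $Y_\mu(\delta)$ are disjoint.

A trajectory of $b_s$ lies in $Y_\mu(C)$ during an interval of time.
It lies in $Y_\mu(\delta)$ during all but a bounded part of this interval.
On $Y_\mu(C)$ the norm of a vector is comparable to its coordinate of weight $\mu$.
So each $x$ determines disjoint intervals $I_\mu\subset[0,t]$ with integer endpoints, covering all but a bounded length, such that
\[
[b_su(x)\bv]\in Y_\mu(\delta)\ \ (s\in I_\mu),\qquad|b_tu(x)\bv|\asymp|\bv|\exp\bigl(\textstyle\sum_\mu\langle\mu,b\rangle|I_\mu|\bigr).
\]
There are $(1+t)^{O(1)}$ possible systems of intervals.
It is enough to show that the set $E$ of those $x$ with a given system has measure $\ll\exp(-\sum r(\mu)|I_\mu|)$.

For each active $j$ choose a root $\beta_j$ of $\ell_j$ with $\langle\mu,\beta_j\rangle<0$.
For $p\in Y_\mu(\delta)$, the functions $z_{\beta_j}(u(x)p)$ and the inactive coordinates of $x$ form a uniformly bi-Lipschitz coordinate system on $|x|\le\delta$.
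Indeed, at the centre of the chart their differential is a diagonal sign matrix.

Take nested dyadic partitions of $L(k_v)$, indexed by integers $s$, whose cells have sides comparable to and smaller than $\delta e^{-s(1\pm\tau_j)}/4$.
Let $E_s$ be the union of the cells of level $s$ which meet $E$.
Suppose that $I_\mu=[s,s']$.
For $x\in E_{s'}$ the point $[b_{s'}u(x)\bv]$ lies in $Y_\mu(1)$.
Hence
\[
|z_{\beta_j}([b_su(x)\bv])|\le e^{-(s'-s)\langle\beta_j,b\rangle}.
\]
Rescale a cell of $E_s$ by $b_s$ and use the coordinate system above.
This gives $|E_{s'}|\ll e^{-r(\mu)(s'-s)}|E_s|$.
The sets $E_s$ decrease, so multiplying these inequalities finishes the proof.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $\bv$ lie in a finite-dimensional representation of $G(k_\infty)$.
If no vector $u(x)\bv$ with $x\in L(k_\infty)$ has a component of positive $Z$-weight, then $\bv$ is $G(k_\infty)$-invariant.
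\end{lemma}

\begin{proof}
Project away from the invariants and apply Engel's theorem to the span of the $u(x)\bv$.
This reduces us to the case where $L(k_\infty)$ kills $\bv$.
After complexification we have $n$ copies of $\mathfrak e_6$, each with the standard $L$.

In each copy, $\ell_{\pm j}$ is a sum of two orthogonal root vectors.
It belongs to an $\mathfrak{sl}_2$-triple with neutral element $\frac32Z\pm e_j$.
So every weight occurring in $\bv$ satisfies $\frac32z\ge|\mu_1|,|\mu_2|$ in each copy.
The sum of the $z$'s is at most $0$, so all these numbers vanish.
Thus $\bv$ is killed by $Z,e_1,e_2$ and by the four triples.

Bracketing with $e_1$ and $e_2$ separates the root vectors.
Hence $\bv$ is killed by the root vectors of the eight roots of the $\ell_j$ and of their negatives.
The differences of these eight roots include $e_1-e_5$, $e_4-e_5$, $e_1-e_3$, $e_3-e_2$ and $e_3+e_5$, which generate $D_5$.
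So they generate $E_6$.
\end{proof}

The space $V_6$ has $Z$-weights $-\frac43,-\frac13,\frac23$.
The first weight space is spanned by a vector $\bw$, and the second is $\fu\bw$.
For $x\in\fu$, the vector $x^2\bw$ vanishes only when $x$ is pure.
So for $x\in L(k_v)$ we have $|u(x)\bw|_v\asymp\max(1,|x|_v)^2$, with equality for almost all $v$.
It follows that $m(x):=\|u(x)\bw\|^{-3}$ is integrable on $L(\A)$.
Put
\[
\mathcal M_t(x):=R^{4n}\sum_{\xi\in L(k)}m\bigl(b_t(x-\xi)\bigr)=\sum_{\xi\in L(k)}\|b_tu(x-\xi)\bw\|^{-3}.
\]
Its integral over $L(\A)/L(k)$ is $\int m$.
It accounts for the major arcs.

\begin{proposition}\label{prop:moments}
Let $\Phi$ be admissible.
\begin{enumerate}
\item We have $\int|\theta_\Phi|\,d\nu_t\ll R^\eps\bigl(1+R^{n(2\tau_1+2\tau_2-1/10)}\bigr)$.
\item There are $\tau_0,\eta>0$ such that for $\tau_1,\tau_2\le\tau_0$ the measures $\nu_t$ are tight, and
\[
|\theta_\Phi(b_tu(x))|\ll\mathcal M_t(x)+\mathcal R_t(x)\qquad\text{with}\qquad\int_{L(\A)/L(k)}\mathcal R_t^{1+\eta}\ll1.
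\]
\end{enumerate}
\end{proposition}

\begin{proof}
For a small $\eps>0$ define
\[
1/\tilde c_i:=\langle\omega_i,(\tfrac16-\eps)\omega_4+2\eps\omega_6+\eps^2\rho\rangle,\qquad\Psi:=\textstyle\sum_ih_i^{\tilde c_i}.
\]
Then $\tilde c_i=c_i+O(\eps)$, with $\tilde c_i>c_i$ for $i\le5$ and $\tilde c_6<3$.
Since the weight used is strictly dominant, $\sum_{j\sim i}\tilde c_i/(2\tilde c_j)<1$ for all $i$.
By \eqref{eq:thetabound}, there is $\eta_1>0$ with
\begin{equation}\label{eq:split}
|\theta_\Phi|\ll h_6^3+\Psi^{1-\eta_1}.
\end{equation}

For a large $t_0$, let $\mathcal A\psi(g)$ be the mean of $\psi(b_{t_0}u(y)g)$ over $y\in\prod_{v\mid\infty}\mathcal B_v$.
Translation invariance of the torus gives $\int\psi\,d\nu_{t+t_0}=\int\mathcal A\psi\,d\nu_t$.
Let $\kappa$ be the largest of all the numbers $\kappa(\mu,\tilde c_i)$.
Apply Lemma~\ref{lem:local} to the exceptional line of \eqref{eq:unique}, and \eqref{eq:unique} itself to the other lines.
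For any $\eps'>0$ and some $\eta_2>0$ we get
\[
\mathcal A\Psi\le C_{\eps'}e^{n(\kappa+\eps')t_0}\Psi+C(t_0)\Psi^{1-\eta_2}\le e^{n(\kappa+2\eps')t_0}\Psi+C'(t_0),
\]
once $t_0$ is large.
Now iterate and use Lemma~\ref{lem:table}.
Since $h_6\ll R^{O(1)}$ on the support of $\nu_t$, we have $h_6^3\ll R^{O(\eps)}\Psi$ there, and (1) follows.

From now on $\eps$ is fixed.
If $\tau_0$ is small, then $\kappa<0$, and hence
\begin{equation}\label{eq:Psi}
\int\Psi\,d\nu_t\ll1.
\end{equation}
This gives tightness, because $\Psi$ is proper.
By \eqref{eq:split} it remains to treat $h_6^3$.

Let $\Pi$ be the projection of $V_6$ onto $\fu\bw/L\bw$.
It is invariant under $u(L)$, and $b_t$ acts on its image with exponents $-\frac13+O(\tau_0)$.
Let $\bv\in G(k)\bv_6$ satisfy $\Pi\bv=0$.
If its $\bw$-coordinate is nonzero, it is a multiple of $u(\xi)\bw$ with $\xi\in L(k)$, and it is accounted for by $\mathcal M_t$.
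Otherwise its middle component is $x\bw$ with $x\in L$ pure, so $x=0$.
Then $\bv$ has weight $\frac23$, and $\|b_tu(x)\bv\|\gg1$ for all $x$.

For the other vectors put $\lambda(\bv):=\prod_{v\mid\infty}|\Pi\bv|_v/|\bv|_v\ll1$.
For a small $\delta>0$ define, on the supports of the $\nu_t$,
\[
\Psi'(g):=\max\bigl\{\|\bv\|^{-3-\delta}\lambda(\bv)^{-2\delta}\bigm|\bv\in gG(k)\bv_6,\ \Pi\bv\ne0,\ \|\bv\|\le1\bigr\},
\]
with the value $0$ if the set is empty.
We have $h_6^3\ll\mathcal M_t+\Psi'^{\,3/(3+\delta)}+1$.
So it suffices to bound $\int\Psi'\,d\nu_t$.

At an infinite place the expression in braces is $|\bv|_v^{-3+\delta}|\Pi\bv|_v^{-2\delta}$.
By Lemmas~\ref{lem:table} and~\ref{lem:local}, averaging the first factor gives the exponent $-4\delta/3$.
The second factor grows with exponent at most $2\delta/3+O(\delta\tau_0)$.
The sum is negative.
Using \eqref{eq:unique} as before, we obtain for large $t_0$
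\begin{equation}\label{eq:second}
\mathcal A\Psi'\le\tfrac12\Psi'+C(t_0)\,h_5^{(3+\delta)/2}\lambda_\ast^{-2\delta}.
\end{equation}
Here $\lambda_\ast(g)$ is the minimum of $1$ and of the $\lambda(\bv)$ with $\bv\in gV_6(k)$, $\Pi\bv\ne0$ and $\|\bv\|\le C(t_0)$.
We claim that
\begin{equation}\label{eq:nonconc}
\nu_t\{\lambda_\ast<\varrho\}\ll_{t_0}\varrho^{\,\eta_3}\qquad(0<\varrho<1),
\end{equation}
with $\eta_3>0$ depending only on $n$.
Granting this, recall that $\tilde c_5>3/2$.
For small $\delta$, H\"older's inequality and \eqref{eq:Psi} bound the integral of the last term of \eqref{eq:second}.
Iteration then gives $\int\Psi'\,d\nu_t\ll1$.

To prove \eqref{eq:nonconc}, we may take $g=b_tu(x)$ with $x$ in a fixed ball of $L(k_\infty)$.
Scaling by $k^\times$, we may assume that $\bv$ lies in the lattice $gV_6(\cO_k)$ and is bounded at each infinite place.
By integrality $\lambda(\bv)\gg R^{-n/2}$.
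So, by monotonicity, it suffices to treat $\varrho\ge R^{-\eta_4}$ for some small fixed $\eta_4$.

If $\lambda(\bv)<\varrho$, then $\Pi\bv\ll\varrho^{1/n}$ at some infinite place.
Take a unimodular map $d$ of the real space $V_6(k_\infty)$ which contracts the kernel of this component of $\Pi$ and expands a complement, the ratio being $\varrho^{1/n}$.
Then $d\bv\ll\varrho^{\eta_5}$ for some $\eta_5>0$.
We use the theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}.
It applies to a polynomial family of lattices of bounded degree, in which every primitive sublattice has covolume $\gg1$ somewhere on the ball.
It says that the set of parameters with a nonzero vector shorter than $\varrho'$ has measure at most a constant times a fixed positive power of $\varrho'$.

We verify the hypothesis for $d\,b_tu(x)V_6(\cO_k)$.
The Pl\"ucker vector $\mathbf p$ of a proper nonzero sublattice of lower rank is not $G(k_\infty)$-invariant, since $V_6(k)$ is irreducible.
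By Lemma~\ref{lem:invariant}, the part of $u(x)\mathbf p$ of positive $Z$-weight is a nonzero polynomial in $x$.
Its coefficients are rational with bounded denominators.
Hence $\sup_x|b_tu(x)\mathbf p|\gg R^{1/3-O(\tau_0)}$.
The map $d$ changes this by a factor $\varrho^{O(1)}$, which is harmless for small $\eta_4$.
This proves \eqref{eq:nonconc}.
\end{proof}

\begin{proposition}\label{prop:equi}
If $\tau_1=\tau_2=0$, then $\nu_t$ converges to the invariant probability measure on $\mathcal X$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By strong approximation it suffices to work on $G(k_\infty)/\Gamma$ for a congruence subgroup $\Gamma$.
There $\nu_t$ is the invariant measure on the compact orbit $b_tu(L(k_\infty))\Gamma$.
It is uniquely ergodic for a suitable one-parameter unipotent subgroup.
By tightness, any limit along a sequence $t_i\to\infty$ is a probability measure.

By the theorem of Mozes and Shah \cite[Theorem 1.1]{MS}, the limit is the homogeneous measure on a closed orbit $g_0J\Gamma$.
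Moreover, there are $g_i\to g_0$ in the supports of the $\nu_{t_i}$ such that these supports lie in $g_iJ\Gamma$ for large $i$.
The connected group $J$ has a Lie algebra $\mathfrak j$ defined over $\Q$ \cite[Proposition 3.2]{Sha}, and it fixes an integral Pl\"ucker vector $\mathbf p$ of $\mathfrak j$.

Write $g_i=b_{t_i}u(x_i)\gamma_i$.
Then $L(k_\infty)\subset\mathrm{Ad}(\gamma_i)\mathfrak j$, so $\gamma_i\mathbf p$ is fixed by $u(L(k_\infty))$.
Hence $b_{t_i}\gamma_i\mathbf p=g_i\mathbf p$, which is bounded.
By integrality, $\gamma_i\mathbf p$ has no component of positive $Z$-weight for large $i$.
Lemma~\ref{lem:invariant} shows that $\mathfrak j$ is an ideal.
It contains $L(k_\infty)$, so $J=G(k_\infty)$.
\end{proof}

\section{Counting points}

We first recall the distribution of points on the whole cone.
Let $\Phi$ be admissible and let $\varphi$ be bounded and continuous on $\fu^\ast(\A)$.
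Then
\begin{equation}\label{eq:flag}
\lim_{R\to\infty}R^{-8n}\sum_{Q\in\cS(k)\setminus0}(\varphi\Phi)(Q/R)=\int_{\cS(\A)}\varphi\Phi.
\end{equation}
This is a form of the equidistribution of rational points on flag varieties \cite[\S6]{Pey}.
It follows from the argument of \cite{EM}.
We have $\cS\setminus0=\Spin_{10}/P^1$ with $P^1=\SL_5\ltimes\mathbb G_a^{10}$, and both groups have Tamagawa number $1$.
Suppose first that the test function has compact support on the adelic points of this quotient.
Pair the sum with a bump function on $\Spin_{10}(\A)/\Spin_{10}(k)$ and unfold.
One obtains integrals over translates of $P^1(\A)/P^1(k)$ which expand $\mathbb G_a^{10}$, and these equidistribute by mixing.
In general, sort the vectors by their content $\fg$ outside $\Sigma$.
Each content contributes $O(\rN\fg^{2+\eps-8})$ uniformly in $R$, so dominated convergence applies.

\begin{theorem}\label{thm:count}
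For every admissible $\Phi$,
\[
\lim_{R\to\infty}R^{-4n}\sum_{Q\in\cV(k)\setminus0}\Phi(Q/R)=\int_{\cV(k_\Sigma)}\Phi_\Sigma\cdot\prod_{v\notin\Sigma}\int_{\cV(k_v)}W_v,
\]
and the product converges absolutely.
\end{theorem}

\begin{proof}
Take $\tau_1=\tau_2=0$ and put $\Theta_t(x):=\theta_\Phi(b_tu(x))$.
By \eqref{eq:fourier}, the expression on the left is $\int\Theta_t$, taken over $L(\A)/L(k)$.
For $w\in C_c^\infty(L(\A))$ put $w_t(x):=\sum_{\xi\in L(k)}w(R(x-\xi))$.
Its support has measure tending to $0$.
Put $\widehat\Phi(x):=\int_{\cS(\A)}\Phi(Q)e(\langle Q,x\rangle)\,dQ$.
Unfolding and using \eqref{eq:flag}, we get
\begin{equation}\label{eq:major}
\lim_{t\to\infty}\int w_t\Theta_t=\int_{L(\A)}w\,\widehat\Phi.
\end{equation}
By Proposition~\ref{prop:moments}(2), this limit is $O(\int|w|m)$.
Hence $\widehat\Phi\ll m$, and $\widehat\Phi$ is integrable on $L(\A)$.

Now let $0\le w\le1$, and let $\psi:\mathcal X\to[0,1]$ be a continuous cutoff with compact support.
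Regard $\psi$ as a function of $x$ through $b_tu(x)$, and write
\[
\int(1-w_t)\Theta_t=\int\psi\Theta_t-\int w_t\psi\Theta_t+\int(1-w_t)(1-\psi)\Theta_t.
\]
The first term tends to $\int_{\mathcal X}\psi\theta_\Phi$ by Proposition~\ref{prop:equi}, and the second tends to $0$.
Let $\psi$ increase to $1$.
Then $\int_{\mathcal X}\psi\theta_\Phi\to0$, since $\theta_\Phi$ has mean zero.
The contribution of $\mathcal R_t$ to the third term tends to $0$ uniformly in $t$, by tightness and H\"older's inequality.
Therefore
\[
\limsup_{t\to\infty}\Bigl|\int(1-w_t)\Theta_t\Bigr|\ll\limsup_{t\to\infty}\int(1-w_t)\mathcal M_t=\int_{L(\A)}(1-w)m.
\]
Letting $w$ increase to $1$ in this bound and in \eqref{eq:major}, we find that $\int\Theta_t\to\int_{L(\A)}\widehat\Phi$.

This integral factors into local ones.
By transversality and Fourier inversion, these are the local integrals over $\cV$ in the statement.
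For $W_v$ one applies this to each shell $\ord_vQ=j$, whose contribution is $O(q_v^{-2j})$.
Finally, \eqref{eq:mass} and Lemma~\ref{lem:integral} give $\int_{\cV(k_v)}W_v=1+O(q_v^{-2})$; see \eqref{eq:weighted} below.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Enlarge $\Sigma$ so that $\cO_\Sigma$ is principal, and so that Lemma~\ref{lem:integral} holds and $c$ is a unit outside $\Sigma$.
Each square class has a squarefree representative $D\in\cO_\Sigma$, unique up to $\cO_\Sigma^{\times2}$.
In a given family, $\rN\fd_D$ is a constant times $\prod_{v\in\Sigma}|D|_v$.
Let $f\ge0$ be smooth and compactly supported in the prescribed square classes of $k_\Sigma^\times$.
By the squarefree sieve,
\[
R^{-4n}\sum_{D\text{ squarefree}}f(D/R^4)\longrightarrow I(f):=\int f\cdot\prod_{v\notin\Sigma}(1-q_v^{-2}).
\]
We shall prove that
\begin{equation}\label{eq:goal}
R^{-4n}\sum_{D\text{ squarefree}}f(D/R^4)\,|\Sel(D)\setminus\{0\}|\longrightarrow I(f)\prod_{v\in\Sigma}\frac{|\cL_v|}{|M_{D_v}(k_v)|}.
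\end{equation}
The theorem follows from this by a partition of unity for $\cO_\Sigma^{\times2}$ and summation over dyadic ranges.
For large $R$, no fixed square class occurs in \eqref{eq:goal}.
So we may assume that $M_D(k)=0$, and that the standard discriminant is not a square in $F$ if $F$ is a field, or in $k$ otherwise.

The group $H(k_\Sigma)$ acts properly on the locus $D\ne0$.
So we can choose a smooth $\Phi_\Sigma\ge0$, compactly supported where $D\ne0$, whose orbital integral is $f(D)$ on the classes in $\prod\cL_v$ and zero on the others.
For $v\notin\Sigma$, let $\Phi_v$ be the indicator function of the integral points with $\ord_vD\le1$.
These points are primitive, so $W_v=1$ on them.
Put $\Phi:=\Phi_\Sigma\otimes\bigotimes_{v\notin\Sigma}\Phi_v$ and $\Lambda:=\prod_{v\notin\Sigma}\mathrm{vol}\,H(\cO_v)$.

By \eqref{eq:orbits} and Lemma~\ref{lem:integral}(1), $\Lambda$ times the left side of \eqref{eq:goal} equals
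\begin{equation}\label{eq:unfold}
R^{-4n}\int_{H(\A)/H(k)}\ \sum_{Q\in\cV(k)\text{ of nonzero class}}\Phi(hQ/R)\,dh.
\end{equation}
By \eqref{eq:mass} and the product formula, $\Lambda$ times the right side is $\int_{\cV(\A)}\Phi$.
Since $H(\A)/H(k)$ has volume $1$, we must show that \eqref{eq:unfold} tends to $\int_{\cV(\A)}\Phi$.

\medskip\noindent\emph{The cusp.}
A Siegel set for $H$ consists of bounded translates of the elements $\exp(tb')$, where now $\tau_1,\tau_2\ge0$ are arbitrary, and $\tau_1=\tau_2$ if $F$ is a field.
The part where $R^{\tau_1}$ and $R^{\tau_2}$ lie in given dyadic ranges has volume $O(R^{-2n(\tau_1+\tau_2)})$.
The bounded translates of $\Phi$ are dominated by one admissible function.
So by \eqref{eq:fourier} and Proposition~\ref{prop:moments}, such a part contributes to \eqref{eq:unfold}
\[
\begin{cases}
O(R^{-2n(\tau_1+\tau_2)})&\text{if }\max\tau_i\le\tau_0,\\
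O(R^{\eps-2n\tau_0}+R^{\eps-n/10})&\text{if }\tau_0\le\max\tau_i\le3/20.
\end{cases}
\]

Suppose now that $\max\tau_i\ge3/20$.
After applying the Weyl element of $H(k)$, we have to count points whose coordinate of weight $(i,j)$ is $O(R^{1-i\tau_1-j\tau_2})$ at each infinite place.
The denominators are bounded, and we clear them.
We use the fact that a coset of an ideal $\mathfrak a$ has $O(1+V/\rN\mathfrak a)$ points in a product of discs of volume $V$.

\smallskip
First let $F=k\times k$, so that the model is standard.
By the symmetry $\sigma$ we may assume $\tau_1\ge3/20$.
Each rational orbit contributes $O(R^{-4n})$ in total to \eqref{eq:unfold}.
So it suffices to count the solutions of \eqref{eq:w} with
\[
0\ne\mathsf a\ll R^{2-2\tau_1},\qquad0\ne\mathsf z\ll R^{3-5\tau_1},\qquad D\ll R^4.
\]
Fix $\mathsf a$ and $\mathsf z$, and let $\fg$ be the ideal of largest norm with $\fg^2\mid(4\mathsf a^5,\mathsf z^2)$.
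The congruence $\mathsf w^2\equiv-4\mathsf a^5\pmod{\mathsf z^2}$ puts $\mathsf w$ into $O(R^\eps)$ classes modulo $\mathsf z^2/\fg$.
At each infinite place, $\mathsf w$ is within $O(R^2|\mathsf z|)$ of a square root of $-4\mathsf a^5$.
So there are $O(R^\eps(1+R^{2n}\rN\fg/|\rN\mathsf z|))$ values of $\mathsf w$.

For fixed $\mathsf a$ there are $O(R^\eps)$ possible ideals $\fg$.
For each of them, the sum of $\rN\fg/|\rN\mathsf z|$ over $\mathsf z\in\fg$ is $O(R^\eps)$.
The number of orbits is therefore
\[
\ll R^{n(5-7\tau_1)+\eps}+R^{n(4-2\tau_1)+\eps}\ll R^{n(4-1/20)+\eps}.
\]

\smallskip
Next let $F$ be a field, and put $y:=R^{\tau_1}=R^{\tau_2}$.
The standard coordinates take values in $F$.
Conjugation exchanges the coordinates of weights $(i,j)$ and $(j,i)$, up to constant factors.
If $s_0=0$, then $t_0=0$ and $\mathsf z=0$, so the class is zero.
Hence $s_0t_0\ne0$ and $y^3\ll R$.
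Three of the equations of $\cV$ are
\begin{equation}\label{eq:three}
\begin{gathered}
s_0s_1'-t_0t_2=s_1s_0'-t_1^2,\qquad s_0s_2+t_0t_1'=s_1^2+t_1t_0',\\
s_0t_1'+t_0s_1'=s_0't_0'+s_1t_1.
\end{gathered}
\end{equation}
Two further equations express $s_0s_2'$ and $s_0t_2'$ in terms of the other coordinates.

Let $x\in\mathbb P^1(k)$ be the line $ks_0\subset F$, and let $\mathrm{Ht}(x)$ be its height relative to $k$.
Let $\fg\subset\cO_k$ be the content of $s_0$.
Then $\mathrm{Ht}(x)\rN\fg\ll(R/y^3)^n$, and $(x,\fg)$ leaves $O(R^\eps)$ choices for $s_0$.

The coordinates $s_1$ and $s_0'$ are $O(R/y)$, and they determine $t_1$ and $t_0'$.
By the first equation in \eqref{eq:three}, $s_1s_0'\equiv t_1^2$ modulo $\fg\cO_F$, up to a bounded factor.
Given $s_1$, this fixes $s_0'$ modulo $\fg\cO_F/(\fg,s_1)$.
Summing the norm of $(\fg,s_1)$ over $s_1$, we find $O(R^\eps(R/y)^{4n}\rN\fg^{-2})$ pairs $(s_1,s_0')$.

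By \eqref{eq:three}, the vector $(t_2,s_1',t_1',s_2)$, which is $O(Ry)$, is now determined up to a multiple of $(s_0^3,s_0^2t_0,-s_0t_0^2,t_0^3)$.
The admissible multiples form a $k$-line of height $\asymp\mathrm{Ht}(x)^3$.
This leaves $O(1+(Ry)^n\mathrm{Ht}(x)^{-3})$ choices.
There are $O(Y^2)$ points $x$ of height at most $Y$.
Summing over $x$ and $\fg$, the number of points is
\[
\ll R^\eps(R/y)^{4n}\bigl((R/y^3)^{2n}+(Ry)^n\bigr).
\]
We multiply by the volume $y^{-4n}$ and obtain $O(R^{n(4-1/20)+\eps})$ again.

\smallskip
In both cases only $O(\log^2R)$ dyadic ranges contain points.
We conclude that \eqref{eq:unfold} is bounded.
Moreover, the contribution from outside a large compact subset of $H(\A)/H(k)$ has arbitrarily small upper limit.
Let $\rH^1_\Sigma$ denote the classes unramified outside $\Sigma$.
Taking all local conditions in turn, we obtain in particular
\begin{equation}\label{eq:upper}
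\sum_{\rN\fd_D\le X}|\rH^1_\Sigma(k,M_D)|\ll X.
\end{equation}

\medskip\noindent\emph{The sieve.}
Let $\psi\ge0$ be continuous and compactly supported on $H(\A)/H(k)$.
For a function $\Phi'$ put
\[
J(\Phi'):=R^{-4n}\int\psi(h)\sum_{Q\in\cV(k)\setminus0}\Phi'(hQ/R)\,dh.
\]
For finite $\Sigma'\supset\Sigma$, let $\Phi^{\Sigma'}\ge\Phi$ be obtained from $\Phi$ by replacing $\Phi_v$ by $W_v$ outside $\Sigma'$.
By strong approximation we may take $h$ integral outside $\Sigma$, so its translates $\Phi^{\Sigma'}(h\,\cdot)$ are admissible.
Theorem~\ref{thm:count} and dominated convergence give $J(\Phi^{\Sigma'})\to\int\psi\cdot\int\Phi^{\Sigma'}$.

For $v\notin\Sigma$, let $m_v(\epsilon)$ be the largest orbital integral of $W_v$ over the points with $\ord_vD\in\{2\epsilon,2\epsilon+1\}$, divided by $\mathrm{vol}\,H(\cO_v)$.
The function $W_v$ is the sum over $j$ of $q_v^{2j}$ times the indicator of the points divisible by $\varpi^j$.
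So Lemma~\ref{lem:integral} gives $m_v(1)\ll1$ and $m_v(\epsilon)\ll\epsilon q_v^\epsilon$.
Thus
\begin{equation}\label{eq:weighted}
\sum_{\epsilon\ge1}m_v(\epsilon)q_v^{-2\epsilon}\ll q_v^{-2}.
\end{equation}

The difference $J(\Phi^{\Sigma'})-J(\Phi)$ comes from points for which $D$ has square part $\ff^2$, with $\ff\ne1$ prime to $\Sigma'$.
For such points $\rN\fd_D\ll R^{4n}/\rN\ff^2$, and each square class arises from $O(1)$ values of $D$.
The class of $Q$ is unramified outside $\Sigma$ and $\ff$.
Allowing ramification at one more place multiplies the number of classes by at most $5$.
Unfolding and using \eqref{eq:upper}, we get
\[
J(\Phi^{\Sigma'})-J(\Phi)\ll\sum_{\ff\ne1}\ \prod_{v\mid\ff}5\,m_v(\ord_v\ff)\,q_v^{-2\ord_v\ff}\ll\sum_{v\notin\Sigma'}q_v^{-2},
\]
uniformly in $R$.
Letting $\Sigma'$ grow, we conclude that $J(\Phi)\to\int\psi\cdot\int\Phi$.

It remains to remove the points of class zero from $J(\Phi)$.
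These have class zero at every place.
If $v\notin\Sigma$ splits completely in $k(M)$, then by \eqref{eq:mass} the zero classes carry at most $3/4$ of $\int\Phi_v$.
We restrict $\Phi_v$ to the zero classes at arbitrarily many such places and apply Theorem~\ref{thm:count}.
This shows that their contribution tends to $0$.

Finally let $\psi$ increase to $1$.
By the estimates in the cusp, \eqref{eq:unfold} tends to $\int_{\cV(\A)}\Phi$.
This proves \eqref{eq:goal} and Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:malle}]
Take $M=\Z/5\Z$.
Each quintic $\mathcal D_5$-extension corresponds to exactly four pairs $(D,\xi)$ with $D\ne1$ and $0\ne\xi\in\rH^1(k,M_D)$.
Outside $\Sigma$ its discriminant is $\fd_D^2\ff^4$, where $\ff$ is the product of the places at which $\xi$ ramifies.
By \eqref{eq:upper}, the pairs with given $\ff$ number $O(X^{1/2}\prod_{v\mid\ff}5q_v^{-2})$.
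This is summable, so we may apply Theorem~\ref{thm:main} to each $\ff$ and each set of local data, and add the results.
By \cite{DW},
\[
|\mathcal F(X)|\sim\operatorname*{Res}_{s=1}\zeta_k(s)\prod_{v\in\Sigma}\frac{1-q_v^{-1}}{2\,\rN\fd_{D_v}}\prod_{v\notin\Sigma}(1-q_v^{-2})\cdot X.
\]
A local pair $(D_v,\xi_v)$ comes from $5/|M_{D_v}(k_v)|$ homomorphisms to $\mathcal D_5$.
This gives the stated constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isogeny}]
Take $M=\ker\phi$, and let $\cL_v$ be the image of the local Kummer map.
Outside $\Sigma$ this image is the unramified subgroup, so the first assertion follows.
Suppose that $\phi$ is an isogeny of elliptic curves and $c=1$.
The average size is $2$, so the Selmer group of $\phi_D$ vanishes with lower density at least $3/4$.
By Cassels' formula, the Selmer group of the dual isogeny has the same order for all but finitely many $D$.
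When both vanish, so does the $5$-Selmer group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Take $M=\Z/5\Z$ and the unramified local conditions.
By class field theory, $\Sel(D)$ is dual to the relative class group modulo $5$.
The local factor is $1/5$ at a split infinite place and $1$ at every other place.
\end{proof}

\section{Examples}

\begin{example}
Take $k=\Q$ and $M=\mu_5$.
The point
\[
(s_0,s_1,s_2;s_0',s_1',s_2')=(0,2,1;1,0,-3),\qquad(t_0,t_1,t_2;t_0',t_1',t_2')=(1,1,-1;-2,2,1)
\]
lies on $\cV_{-47}$.
Its two quadratic forms are $-(2x_0^2+x_0x_1+6x_1^2)$ and $-(4y_0^2-y_0y_1+3y_1^2)$.
We have $(\mathsf a,\mathsf z,\mathsf w)=(-2,1,\pm9)$.
This records that $(9+\sqrt{-47})/2$ generates the fifth power of a prime above $2$ in $\Q(\sqrt{-47})$, whose Hilbert class field is the splitting field of $\mathrm{Bru}(1,0;X)$.
\end{example}

\begin{example}
For $a=1$, the isogeny in Theorem~\ref{thm:KRS} is a twist of $X_1(11)\to X_0(11)$.
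Its local ratio is $5$ at $11$ if $11$ splits in $\Q(\sqrt D)$, and $1/5$ at infinity if $D>0$.
All the other local ratios are $1$.
Let $D<0$ run over the fundamental discriminants in which $11$ does not split; $D=-47$ is one of them.
The Selmer group has average size $2$.
So the number of fields classified by Theorem~\ref{thm:KRS} is at most $1/4$ on average over these twists.
At least three quarters of the twists have rank $0$ and no $5$-torsion in their Tate--Shafarevich groups.
\end{example}

\begin{example}
Let $k=\Q$, and let $M$ be given by a character $\psi$ of order $4$ with values in $\mathbb F_5^\times$.
The twists of $\psi$ cut out all the cyclic quartic fields $K$ containing the quadratic field of $\psi^2$.
With the unramified local conditions, Theorem~\ref{thm:main} counts the faithful eigenspaces of $\mathrm{Cl}(K)/5$.
Each of them has average size $2$ for imaginary $K$ and $6/5$ for real $K$.
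\end{example}

\begin{example}
For $k=\Q$, the sum over $\varrho$ in Corollary~\ref{cor:malle}, divided by $10$, is $3/5$ at infinity and $774/625$ at $5$.
It is $1+p^{-1}+2p^{-2}$ for $p\equiv\pm1\pmod5$ and $1+p^{-1}$ for the other primes.
The constant is therefore
\[
\frac{1161}{1250\,\pi^2}\prod_{p\equiv\pm1\ (\mathrm{mod}\ 5)}\Bigl(1+\frac2{p(p+1)}\Bigr).
\]
\end{example}

We close with two limitations of the method.

\begin{remark}
Proposition~\ref{prop:equi} is not effective.
So Theorem~\ref{thm:main} has no error term and is not uniform in $M$.
It counts quintic extensions with Frobenius group of order $20$ whose Galois closure contains a given quadratic field, but we cannot sum over that field.
\end{remark}

\begin{remark}
The argument depends on the fact that $4$ is exactly half of the index of the spinor tenfold.
We know no comparable description of the twists of a module of order $7$, which would be needed to count the dihedral septic extensions considered at the end of \cite{KRS}.
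\end{remark}

\end{document}
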